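\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ni}{Ni}
\newcommand{\Def}{\medskip\noindent\textbf{Def:} }

\begin{document}

\title{Orbits of monodromies of rank two Fuchsian systems modulo primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the braid group orbits of tuples of $n\ge5$ monodromy matrices that generate $SL_2(\F_p)$, for all primes $p$ above an absolute constant. Once the conjugacy classes of the matrices are fixed and non-central, there is exactly one orbit apart from the reductions of the finite orbits of characteristic zero. In particular the action is transitive for $n\ge7$, and the number $7$ cannot be lowered. This gives strong approximation in the sense of Bourgain, Gamburd and Sarnak for the monodromy manifolds of all Garnier systems in two or more variables. It also determines the components of the Hurwitz spaces of $PSL_2(\F_p)$-covers of the line with at least five branch points.
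\end{abstract}

\section{Introduction}

A Fuchsian system
\[\frac{dY}{dz}=\sum_{i=1}^n\frac{A_i}{z-z_i}\,Y,\qquad A_i\in\mathfrak{sl}_2(\C),\quad \sum_i A_i=0,\]
has monodromy matrices $M_1,\dots,M_n\in SL_2(\C)$ with $M_1\cdots M_n=1$. In this paper a \emph{tuple} always has product $1$. Exchanging two poles in an isomonodromic deformation acts on the tuple by
\begin{equation}\label{braid}
(\dots,M_i,M_{i+1},\dots)\mapsto(\dots,M_iM_{i+1}M_i^{-1},M_i,\dots).
\end{equation}
These moves generate an action of the braid group. Pure braids preserve the conjugacy class of each entry.

\Def An \emph{orbit} is an orbit of the pure braid group on tuples taken up to common conjugation. $\square$

\medskip
Algebraic solutions of the Painlev\'e VI equation ($n=4$) and of the Garnier systems ($n\ge5$) give finite orbits. These were classified for $n=4$ by Lisovyy and Tykhyy \cite{LT} and for $n=5$ by Tykhyy \cite{T}. Tykhyy conjectured the answer for all $n$, and Bronstein and Maret \cite{BM} completed the proof after work of Lam, Landesman and Litt \cite{LLL}. We use the following part of the classification.

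\begin{theoremA}[\cite{T,LLL,BM}]
Let $n\ge5$. Suppose that a tuple of non-central matrices generates a Zariski dense subgroup of $SL_2(\C)$ and has a finite orbit. Then $n\le6$, and the orbit has at most $192$ points.
\end{theoremA}

Up to the symmetries listed in \cite{T}, the orbits in question are numbers 3--8 of \cite[Table 9]{T} for $n=5$, and a single one-parameter family for $n=6$.

Formula \eqref{braid} makes sense over $\F_p$, where every orbit is finite. There one expects, following Bourgain, Gamburd and Sarnak \cite{BGS}, that the finite orbits of characteristic zero are the only obstruction to transitivity. Our goal is to prove this for all $n\ge5$.

\Def Let $G=SL_2(\F_p)$, and let $\mathbf C=(C_1,\dots,C_n)$ be non-central conjugacy classes of $G$. We write $\Ni(\mathbf C)$ for the set of tuples in $C_1\times\dots\times C_n$ that generate $G$, up to conjugation by $G$. Such a tuple is \emph{exceptional} if it is the image, under a homomorphism $S\to\F_p$, of a tuple with finite orbit defined over a subring $S\subset\C$. $\square$

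\begin{theorem}\label{main}
There is an absolute constant $p_0$ such that, for every prime $p>p_0$, every $n\ge5$ and every $\mathbf C$, the non-exceptional elements of $\Ni(\mathbf C)$ form exactly one orbit. For $n=5,6$ the exceptional elements are reductions of the orbits of Theorem~A. For $n\ge7$ there are none, so $\Ni(\mathbf C)$ is a single orbit.
\end{theorem}

The bound $7$ is sharp. The one-parameter families of \cite{T} for $n=5$ and $n=6$ contain tuples that generate $SL_2(\Z)$, and these give exceptional orbits for every $p$. The theorem has two direct consequences.

\begin{corollary}\label{hurwitz}
Let $p>p_0$ and $n\ge7$, and fix $n$ non-trivial conjugacy classes of $PSL_2(\F_p)$. Consider the Hurwitz space of connected $PSL_2(\F_p)$-covers of $\PP^1_\C$ with $n$ ordered branch points and these local monodromies. It is connected if one of the classes consists of involutions. Otherwise it has exactly two components.
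\end{corollary}

\begin{corollary}\label{approx}
Let $M$ be a tuple of $n\ge5$ non-central matrices in $SL_2(\Z)$ generating a Zariski dense group. If $n\le6$, assume that its orbit is infinite. For all large $p$, every non-exceptional element of $\Ni(\mathbf C)$, where $\mathbf C$ lists the classes of $M$ modulo $p$, is the reduction of an integral tuple in the orbit of $M$.
\end{corollary}

Sections \ref{small} and \ref{large} concern four matrices, one of which has a generic trace. We show that, for suitable traces, an orbit is either of bounded size or has at least $p$ points, and that there is only one large orbit. Section \ref{zero} shows that for $n\ge5$ a generic trace can be produced by braiding, unless the whole orbit has bounded size. Sections \ref{mainorbit} and \ref{proof} combine these facts. The relation to earlier work is discussed in Section \ref{discussion}.

\section{Trace formalism}

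Throughout, $p$ is a large prime, $k=\overline{\F}_p$, and $\chi$ is the Legendre symbol. A set is \emph{bounded} if its size is at most an absolute constant. ``Unboundedly many'' means that the number tends to infinity with $p$, uniformly in the other data.

A collection of matrices is \emph{irreducible} if it has no common eigenvector over the algebraic closure. It is \emph{monomial} if in some basis over the algebraic closure every member is diagonal or antidiagonal. A non-central matrix of trace $\pm2$ is \emph{parabolic}. We use two consequences of Dickson's list of subgroups. First, the image in $PGL_2(k)$ of an irreducible non-monomial finite subgroup of $SL_2(k)$ has trivial centralizer and index at most $2$ in its normalizer. Second, an irreducible pair in $G$ whose members have orders greater than $10$ generates $G$.

\Def The \emph{order} of a trace $x=\lambda+\lambda^{-1}$ is the order of $\lambda$. A trace is \emph{primitive} if, up to sign, it is the trace of a generator of a maximal torus of $G$. $\square$

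\medskip
The two kinds of maximal torus have orders $p\mp1$. At most $Lp^{o(1)}$ traces in $\F_p$ have order at most $L$. If $\mu\neq-1$ lies in a torus, then $\chi(2+\tr\mu)=1$ exactly when $\mu$ is a square in that torus. The sign $\chi(4-x^2)$ distinguishes the two tori. So there are unboundedly many primitive $x$ with a prescribed value of $\chi(2-x)$, and likewise of $\chi(2+x)$.

\subsection*{Pairs}

If $A$, $B$, $AB$ have traces $a$, $b$, $x$, then
\[c(a,b;x):=x^2-abx+a^2+b^2-4=\tr(ABA^{-1}B^{-1})-2.\]
The pair is irreducible exactly when $c\ne0$. If $\alpha,\beta$ are eigenvalues of $A,B$, the roots of $c$ in $x$ are $\alpha\beta+(\alpha\beta)^{-1}$ and $\alpha/\beta+\beta/\alpha$. They coincide exactly when $a$ or $b$ is $\pm2$. If $AB$ is diagonal and $x\neq\pm2$, then
\begin{equation}\label{offdiag}
A_{12}A_{21}=B_{12}B_{21}=-c/(x^2-4).
\end{equation}

\begin{lemma}\label{pairs}
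Let $a,b,x\in\F_p$ and $c=c(a,b;x)\ne0$.
\begin{enumerate}
\item[(a)] The pairs in $G$ with these traces form two $G$-conjugacy classes, exchanged by conjugation by a matrix of non-square determinant. If $a=\pm2$, the class of $A$ distinguishes them.
\item[(b)] A matrix of determinant $-c$ conjugates $(A,B)$ to $(A^{-1},B^{-1})$.
\item[(c)] Let $a,b\in\{\pm2\}$ and $\varepsilon=ab/4$. A pair with $A,B$ in prescribed parabolic classes exists if and only if $\chi(2-\varepsilon x)$ has a certain value, determined by those classes.
\end{enumerate}
\end{lemma}

\begin{proof}
Pairs with any given traces exist \cite{Mac}. An irreducible pair is determined by its traces up to $GL_2(\F_p)$ and has scalar centralizer, which gives (a). For (b) use the matrix $AB-BA$. For (c), write the two matrices up to sign as $w\mapsto w+s\det(v,w)v$ and $w\mapsto w+s'\det(v',w)v'$. Their classes are given by $\chi(s)$ and $\chi(s')$, and $2-\varepsilon x=ss'\det(v,v')^2$.
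\end{proof}

\subsection*{Twists and reductions}

By \eqref{braid}, an entry can be moved unchanged to any position, at the cost of conjugating the entries that it passes. Cyclic rotation of a tuple is also realized by a braid.

\Def A \emph{block} is a string of consecutive entries. The \emph{twist} along it is the pure braid that conjugates these entries by their product. A \emph{reduction} of a tuple to a shorter one replaces some blocks by their products. $\square$

\medskip
Every pure braid of a reduction is induced by a pure braid of the original tuple, which conjugates each merged block as a whole. If the product of a block has primitive trace, powers of the twist realize conjugation of the block by its whole centralizer in $G$. For $t=\operatorname{diag}(t,t^{-1})$ we have
\begin{equation}\label{twist}
\tr(tAt^{-1}B)=A_{11}B_{11}+A_{22}B_{22}+A_{12}B_{21}t^2+A_{21}B_{12}t^{-2}.
\end{equation}
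If $A_{12}A_{21}\ne0$ and $B$ is not diagonal, this function takes each value at most four times.

\subsection*{Four matrices}

For a tuple of four matrices put $a_i=\tr M_i=\alpha_i+\alpha_i^{-1}$ and
\[x=\tr M_1M_2,\qquad y=\tr M_2M_3,\qquad z=\tr M_1M_3.\]
These satisfy
\begin{multline}\label{cubic}
x^2+y^2+z^2+xyz=(a_1a_2+a_3a_4)x+(a_2a_3+a_1a_4)y\\+(a_1a_3+a_2a_4)z+4-\sum a_i^2-\prod a_i .
\end{multline}
Every $k$-point of this surface comes from a tuple, which is unique up to conjugation if it is irreducible. The pure braid action is generated by the twists along $M_1M_2$ and $M_2M_3$. On the surface it depends only on the coefficients of \eqref{cubic}; see \cite{CL}. Braids that permute the first three entries permute the roles of $x,y,z$ arbitrarily.

Write $c_{12}=c(a_1,a_2;x)$, $c_{34}=c(a_3,a_4;x)$, $c_{23}=c(a_2,a_3;y)$ and $c_{14}=c(a_1,a_4;y)$. Let $x\ne\pm2$, and conjugate $M_1,M_2$ by an element $t$ of the torus containing $M_1M_2$. By \eqref{offdiag} and \eqref{twist},
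\begin{equation}\label{yt}
y(t)=y_0+ut^2+vt^{-2},\qquad uv=\frac{c_{12}c_{34}}{(x^2-4)^2}.
\end{equation}
The Gram determinant of $1,M_1,M_1M_2,M_1M_2M_3$ for the quadratic form $\det$ is
\[\Delta(x,y)=\det\begin{pmatrix}2&a_1&x&a_4\\a_1&2&a_2&y\\x&a_2&2&a_3\\a_4&y&a_3&2\end{pmatrix}=(x^2-4)\bigl((y-y_0)^2-4uv\bigr).\]
The second equality follows by splitting the matrices into diagonal and antidiagonal parts. Thus, when $uv\neq0$, the roots of $\Delta(x,\cdot)$ are the critical values of $y(t)$.

\Def The trace $a_4$ is \emph{generic} with respect to $a_1,a_2,a_3$ if
\[a_4\notin\{\pm2,\pm a_1,\pm a_2,\pm a_3\}\quad\text{and}\quad\alpha_4\ne\alpha_1^{\pm1}\alpha_2^{\pm1}\alpha_3^{\pm1}.\]
A tuple of four non-central matrices is \emph{generic} if one of its traces is generic with respect to the other three. $\square$

\medskip
This excludes at most twelve values of $a_4$. For generic $a_4$ the polynomials $c_{12},c_{34}$ are coprime, as are $c_{23},c_{14}$. Moreover $c_{34}$ and $c_{14}$ do not vanish at $\pm2$.

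\begin{lemma}\label{forced}
Let $a_4$ be generic and $r\in k$. The polynomial $\Delta(\cdot,r)$ vanishes identically if and only if $a_2,a_3\in\{\pm2\}$ and $r=a_2a_3/2$.
\end{lemma}

In this case we call $r$ the \emph{forced root}.

\begin{proof}
The coefficient of $x^2$ is $r^2-4$. For $r=2$ put $P=a_1-a_4\ne0$ and $Q=a_2-a_3$. Then
\[-\Delta(x,2)=P^2(4-a_2^2)+Q^2(4-a_1^2)-2PQ(2x-a_1a_2),\]
which vanishes identically exactly when $Q=0$ and $a_2^2=4$. For $r=-2$ change the signs of $a_3$ and $a_4$.
\end{proof}

\section{Small orbits of four matrices}\label{small}

Let $\overline K$ be an algebraic closure of the fraction field $K$ of the Witt ring of $k$. The letter $R$ denotes the ring of integers of a sufficiently large finite extension of $K$. Choose an isomorphism $\overline K\cong\C$. Through Teichm\"uller lifts it gives an embedding $\zeta\mapsto\tilde\zeta$ of $k^*$ into $\C^*$. Every embedding of $\F_{p^2}^*$ arises from some choice.

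\Def The \emph{angle} of $r=\zeta+\zeta^{-1}\in k$ is $\varphi(r)=|\arg\tilde\zeta|/2\pi\in[0,1/2]$. $\square$

\Def A tuple of three matrices in $SL_2(k)$ defines a finite Galois cover of $\PP^1_\C\setminus\{0,1,\infty\}$. It has \emph{good reduction} if this cover extends to a finite \'etale cover of $\PP^1_R\setminus\{0,1,\infty\}$. $\square$

\medskip
By Grothendieck's theory of tame covers \cite[XIII]{SGA}, good reduction means that the representation factors through $\pi_1(\mathcal P)$. Here $\mathcal P$ is the line over $k$ with orbifold points of some order $N$ prime to $p$ at $0,1,\infty$. The property depends only on the image of the tuple in $PGL_2(k)$. Indeed, since $p\ne2$, a double cover of a cover with good reduction again has good reduction if it ramifies only above $0,1,\infty$.

The next lemma is a form of a known criterion; compare \cite{BW} and Han's theorem \cite{Mon}. We prove the version that we need.

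\begin{lemma}\label{three}
Let $(A,B,C)$ be a tuple in $SL_2(k)$ with traces $a,b,x$, all different from $\pm2$. Let $r,r'$ be the roots of $c(a,b;\cdot)$.
\begin{enumerate}
\item[(a)] If the tuple has good reduction, then $\varphi(x)$ lies weakly between $\varphi(r)$ and $\varphi(r')$.
\item[(b)] If $\varphi(x^q)$ lies strictly between $\varphi(r^q)$ and $\varphi(r'^q)$ for all $q=1,p,p^2,\dots$, then the tuple has good reduction.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta_1,\theta_2,\theta_3\in(0,1/2)$ be the angles of $a,b,x$. Lying strictly between $\varphi(r)$ and $\varphi(r')$ is equivalent to
\begin{equation}\label{sph}
\theta_i<\theta_j+\theta_l\quad(\{i,j,l\}=\{1,2,3\}),\qquad\theta_1+\theta_2+\theta_3<1,
\end{equation}
and lying weakly between them is equivalent to the weak inequalities.

Denote the orbifold points by $P_1,P_2,P_3$. A rank two bundle $E$ on $\mathcal P$ with trivial determinant and local exponents $\pm\theta_i$ is given by a bundle $E_0$ of degree $0$ on $\PP^1$ and lines $\ell_i$ in its fibres at the $P_i$. Its line subbundles have the form
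\[L=\OO(m)\otimes\OO\bigl(\textstyle\sum\varepsilon_i\theta_iP_i\bigr),\qquad\deg L=m+\sum\varepsilon_i\theta_i.\]
Here $\OO(m)\subset E_0$, with $\varepsilon_i=1$ if it passes through $\ell_i$ and $\varepsilon_i=-1$ otherwise.

(a) The bundle $E$ associated with the representation of $\pi_1(\mathcal P)$ has exponents $\pm\theta_i$. It becomes trivial on a finite \'etale cover, so it is semistable. Since $h^0(E_0)\ge2$, some non-zero section has its value at $P_i$ in $\ell_i$. It generates a subbundle of degree at least $\theta_i-\theta_j-\theta_l$. Since $h^0(E_0(1))\ge4$, there is similarly a subbundle of degree at least $\sum\theta_i-1$. The weak inequalities follow.

(b) Under \eqref{sph}, the degree formula shows that $E$ is semistable exactly when $E_0=\OO^2$ and the three lines are distinct. So there is exactly one semistable $E$. Its Frobenius pullback $E'$ has exponents $\pm\theta_i'$, where $\theta'_i$ are the angles of $a^p,b^p,x^p$. These satisfy \eqref{sph} too.

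We claim that $E'$ is semistable. Suppose that $L\subset E'$ has positive degree. Then $L$ is not horizontal for the canonical connection, because by Cartier descent it would destabilize $E$. Hence $L^{-2}\otimes\Omega_{\mathcal P}$ has a non-zero section. This bundle is
\[\OO(-2m-2)\otimes\OO\bigl(\textstyle\sum(1-\frac1N-2\varepsilon_i\theta'_i)P_i\bigr).\]
The coefficient of $P_i$ has integer part $0$ if $\varepsilon_i=1$ and $1$ if $\varepsilon_i=-1$. So at least $2m+2$ of the signs are negative. Either $m\le-1$, or $m=0$ and at least two signs are negative. In both cases \eqref{sph} gives $\deg L<0$, a contradiction.

By iteration and uniqueness, some iterated Frobenius pullback of $E$ is isomorphic to $E$. By the Lange--Stuhler construction \cite{LS}, which is \'etale local and so applies to $\mathcal P$, the bundle $E$ comes from a representation of $\pi_1(\mathcal P)$ over a finite field. Its local monodromies have the same eigenvalues as $A,B,C$. As $c(a,b;x)\ne0$, the resulting tuple is conjugate to $(A,B,C)$.
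\end{proof}

The \emph{halves} of a tuple of four matrices are $(M_1,M_2,M_3M_4)$ and $(M_1M_2,M_3,M_4)$. The use of Grothendieck's theorem and of purity in the next lemma follows Chen \cite{Chen2}.

\begin{lemma}\label{spread}
Let $M$ be an irreducible non-monomial tuple of four matrices in $SL_2(k)$ whose orbit on the surface \eqref{cubic} has fewer than $p$ points. If both halves of $M$ have good reduction, so do both halves of every tuple in its orbit.
\end{lemma}

\begin{proof}
Let $\Lambda\subset PGL_2(k)$ be the image of the group generated by $M$. Consider $\Lambda$-covers of the $z$-line branched at $0,\tau,1,\infty$. Let $B$ be the component of their Hurwitz space over $\overline K$ that contains $M$. It is a finite \'etale cover of the $\tau$-line $U=\PP^1\setminus\{0,1,\infty\}$.

The stabilizer of the point $(x,y,z)$ acts on the projective tuple through the normalizer of $\Lambda$. So a subgroup of index at most $2$ in this stabilizer fixes the $\Lambda$-cover. The monodromy group of $B\to U$ is therefore a subquotient of $(\Z/2)\wr S_m$ with $m<p$, and its order is prime to $p$. By Grothendieck's theorem, $B$ extends to a finite \'etale cover $\mathcal B\to U_R$ with irreducible special fibre.

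Since $\Lambda$ has trivial centre, tame $\Lambda$-covers have a fine moduli scheme, \'etale over $U_R$ \cite{RW}. Let $\mathcal H$ be its component with generic fibre $B$. We show that $\mathcal H$ has a point of characteristic $p$. As $\tau\to0$, the cover given by $M$ degenerates to an admissible cover of two lines meeting in a node. Its restrictions to the two lines are induced from the covers given by the halves of $M$. By hypothesis it extends to a tame admissible cover over $R$. Such a cover deforms over $R[[s]]$, where $\tau=s^e$ and $e$ is the ramification index at the node \cite{W}. We obtain a map from the connected scheme $\operatorname{Spec}R[[s]][1/s]$ to the moduli scheme. Its image meets both $B$ and the special fibre, as required.

The birational map $\mathcal H\to\mathcal B$ is thus an isomorphism at the generic point of the special fibre. So the universal cover of the family of punctured lines over $B$ extends to an \'etale cover in codimension one of the family over $\mathcal B$. By purity of the branch locus it extends to a finite \'etale cover of that whole family.

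Now let $M'$ be in the orbit of $M$. It determines a point of the compactification of $B$ above $\tau=0$, with punctured formal neighbourhood $\operatorname{Spec}R[[s]][1/s]\to\mathcal B$, where $\tau$ is a power of $s$. Extend the family of punctured lines over $R[[s]]$ in two ways, using the coordinates $z$ and $z/\tau$. Both extensions are smooth, with fibre $\PP^1_R\setminus\{0,1,\infty\}$ over $s=0$. The divisor $s=0$ has generic point of characteristic zero. By Abhyankar's lemma \cite[XIII.5]{SGA}, after adjoining a root of $s$ the cover extends to an \'etale cover across this divisor. Restricting to $s=0$ gives \'etale models of the covers defined by the two halves of $M'$.
\end{proof}

We now vary the isomorphism $\overline K\cong\C$. Part (b) of the next lemma is a standard argument about dilations, as in \cite{AP}.

\begin{lemma}\label{dilate}
Choose the embedding $\F_{p^2}^*\to\C^*$ uniformly at random.
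\begin{enumerate}
\item[(a)] There is an absolute $\delta>0$ such that, for each $\zeta\ne1$, the probability of $|\arg\tilde\zeta|<2\pi\delta$ is less than $1/100$.
\item[(b)] There is an absolute $L_0$ such that, if $X\subset\F_{p^2}^*$ and $|X|>L_0$, then with probability greater than $1/2$ the image of $X$ meets every open arc of length $2\pi\delta/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\zeta$ has order $m$, then $\tilde\zeta$ is a uniform primitive $m$-th root of unity. These roots equidistribute as $m\to\infty$, which settles (a) for large $m$. Decreasing $\delta$ settles the remaining $m$.

Write $\phi$ for Euler's function. The mean of $\tilde\zeta$ has absolute value at most $1/\phi(m)$. Hence, for $h\ge1$,
\[\mathbb E\,\Bigl|\frac1{|X|}\sum_{\zeta\in X}\tilde\zeta^h\Bigr|^2\le\frac1{|X|^2}\sum_{\zeta,\xi\in X}\frac1{\phi(\operatorname{ord}(\zeta/\xi)^h)}.\]
For given $\zeta$, at most $hm^2$ elements $\xi$ have $\operatorname{ord}(\zeta/\xi)^h\le m$. So for fixed $h$ the right side tends to $0$ as $|X|\to\infty$, uniformly in $p$. The Erd\H{o}s--Tur\'an inequality gives (b).
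\end{proof}

\begin{proposition}\label{gap}
Let $a_1,\dots,a_4\in\F_p$ with $a_4$ generic. Assume that either all or none of $a_1,a_2,a_3$ lie in $\{\pm2\}$. If $x$ or $y$ takes more than $L_0$ values on an orbit of $\F_p$-points of \eqref{cubic}, then this orbit has at least $p$ points.
\end{proposition}

\begin{proof}
By symmetry we treat $x$. Let $r_1,r_2$ be the roots of $c_{12}$ and $r_3,r_4$ those of $c_{34}$. They have the form $\zeta+\zeta^{-1}$ with $\zeta=\alpha_1\alpha_2$, $\alpha_1/\alpha_2$, $\alpha_3\alpha_4$, $\alpha_3/\alpha_4$ respectively. By the hypotheses, either they are distinct, or $r_1=r_2=\pm2$ and $r_3=r_4\ne\pm2$.

By Lemma \ref{dilate} we can choose $\overline K\cong\C$ with two properties. Distinct members of $\{r_1,\dots,r_4,2,-2\}$ have angles at least $\delta$ apart; this requires avoiding at most thirty events of probability less than $1/100$. The angles of the values of $x$ on the orbit meet every open subinterval of $[0,1/2]$ of length $\delta/3$. We can then find values $x\ne0,\pm2$ and $x'\ne\pm2$ on the orbit such that:
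\begin{itemize}
\item two of the four angles $\varphi(r_i)$ are smaller than $\varphi(x)$, and two are larger;
\item at least three of them lie strictly on one side of $\varphi(x')$.
\end{itemize}

We claim that the point with coordinate $x$ is represented by a tuple both of whose halves satisfy Lemma \ref{three}(b). Frobenius fixes $x$ and preserves the sets $\{r_1,r_2\}$ and $\{r_3,r_4\}$. So if $\varphi(x)$ separates $\varphi(r_1)$ from $\varphi(r_2)$, a tuple with traces $a_i$ will do.

Otherwise $\varphi(x)$ separates the angles of $r_1,r_2$ from those of $r_3,r_4$. In this case we apply the Okamoto transformation
\[\alpha_i\mapsto\alpha_i/\nu,\qquad\nu^2=\alpha_1\alpha_2\alpha_3\alpha_4.\]
It permutes the monomials in the $\alpha_i$ that make up each coefficient of \eqref{cubic}. So it changes neither the surface nor the action. After it, the roots attached to the two halves are $\{r_2,r_3\}$ and $\{r_1,r_4\}$. Every Frobenius conjugate of either set has one member in $\{r_1,r_2\}$ and one in $\{r_3,r_4\}$, so $\varphi(x)$ separates their angles. In both cases the two roots attached to each half are distinct, so the four traces in use differ from $\pm2$. The claim follows.

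This tuple is irreducible. It is not monomial: otherwise $M_1M_2$ would be diagonal, since $x\ne0$, and irreducibility of the halves would make all four entries antidiagonal. All the $r_i$ would then be $\pm2$.

Suppose that the orbit has fewer than $p$ points. By Lemma \ref{spread}, both halves at the point with coordinate $x'$ have good reduction. But for one of these halves the angles of both roots lie strictly on one side of $\varphi(x')$. This contradicts Lemma \ref{three}(a).
\end{proof}

\section{Large orbits of four matrices}\label{large}

In this section $C_1,\dots,C_4$ are non-central classes of $G$, and one of their traces is generic with respect to the others. After a rotation we may assume that it is $a_4$. Let $\Sigma$ be the set of all tuples in $C_1\times\dots\times C_4$, up to conjugation by $G$.

\Def An orbit in $\Sigma$ is \emph{large} if one of $x,y,z$ takes at least $p^{0.49}$ values on it. $\square$

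\medskip
The next two lemmas use the method of \cite{BGS}.

\begin{lemma}\label{weil}
Let $T$ be a maximal torus of $SL_2$ over $\F_p$, and let $H\subset T(\F_p)$ be a subgroup of order at least $p^{0.6}$. Let $y(t)=y_0+ut^2+vt^{-2}$, with $uv\ne0$, be defined over $\F_p$, and assume that $-2$ is not a critical value. Let $f_i$ be a bounded set of distinct monic irreducible polynomials over $\F_p$ of degree at most $2$, vanishing neither at $\pm2$ nor at a critical value. Choose signs $e$ and $e_i$. If $2$ is a critical value, take for $e$ the constant value of $\chi(2-y(t))$ away from its zeros. Then unboundedly many of the values $y(t)$, $t\in H$, are primitive and satisfy
\[\chi(2+y)=-1,\qquad\chi(2-y)=e,\qquad\chi(f_i(y))=e_i.\]
\end{lemma}

If $2$ is critical, then $2-y(t)$ is a constant times a square, so $e$ is well defined. If $-2$ is critical and $2$ is not, we apply the lemma to $-y$.

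\begin{proof}
Let $T'$ be the torus whose traces have $\chi(4-y^2)=-e$. Let $X$ be the smooth model of the curve $y(t)=\tr\mu$ in $T\times T'$. It is a double cover of $T$. It is geometrically irreducible because $2+y(t)$ has simple zeros.

We count the $\F_p$-points of $X$ at which $t\in H$, $\mu$ generates $T'(\F_p)$, and $\chi(f_i(y))=e_i$. Expand these three conditions in characters. We obtain a combination, with coefficients of total absolute value $p^{o(1)}$, of sums
\[\sum_{X(\F_p)}\psi(t)\,\psi'(\mu)\,\chi(f(y)).\]
Here $\psi$ is trivial on $H$, the order of $\psi'$ is squarefree, and $f$ is a product of distinct $f_i$. The term with $\psi,\psi',f$ trivial contributes at least $|H|p^{-o(1)}$. By Weil's bound \cite{Del}, a sum is $O(\sqrt p)$ unless the corresponding tame sheaf of rank one is geometrically trivial.

Suppose that it is trivial. Then $f=1$, because $f_i(y(t))$ has simple zeros at which $X\to T$ is unramified. At the two points of $X$ above $t=0$, the function $t$ has order $1$ and $\mu$ has orders $2$ and $-2$. If $a,b\in\mathbb Q/\Z$ are the Kummer exponents of $\psi,\psi'$, we get $a+2b=a-2b=0$. The order of $b$ is squarefree, so $2b=0$ and $a=0$.

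It remains to consider $\psi'(\mu)=\chi(2+y)$. The function $2+y$ is a square on $X$ over $k$ only if $2+y(t)$ or $2-y(t)$ is a square in $k(t)$. This means that $2$ is critical. In that case our choices of $e$ and $T'$ give $\psi'(\mu)=-1$ at all but boundedly many points. This term then doubles the main term. So the count is at least $|H|p^{-o(1)}-p^{1/2+o(1)}$.
\end{proof}

\begin{lemma}\label{grow}
On a large orbit, each of $x,y,z$ takes unboundedly many primitive values.
\end{lemma}

\begin{proof}
We have $c_{12}c_{34}\ne(x^2-4)^2$ as polynomials, because $c_{34}(\pm2)\ne0$. So outside a bounded set of values of $x$ we have $uv\ne0,1$ in \eqref{yt}. Consider a point of the orbit with such a value $x=\lambda+\lambda^{-1}$.

(i) \emph{If $x$ has order at least $p^{0.48}$, then $y$ takes unboundedly many values of order at least $p^{0.6}$.} Since $uv\ne0,1$, no component of the curve
\[\mu+\mu^{-1}=y_0+uh+vh^{-1}\]
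is a translate of a subtorus of $\mathbb G_m^2$. By the theorem of Corvaja and Zannier \cite[Corollary 2]{CZ}, such a curve has
\[O\bigl((|H||H'|)^{1/3}+|H||H'|/p\bigr)\]
points in a product $H\times H'$ of finite subgroups. Take $H=\langle\lambda^2\rangle$, and sum over the $p^{o(1)}$ subgroups $H'\subset\F_{p^2}^*$ of order less than $p^{0.6}$. The total is $o(|H|)$, which proves (i).

(ii) \emph{If $x$ has order at least $p^{0.6}$, then $y$ takes unboundedly many primitive values.} This follows from Lemma \ref{weil}, since for $uv\ne1$ the values $2$ and $-2$ are not both critical.

Both statements hold for any ordered pair of the three coordinates. A coordinate with at least $p^{0.49}$ values has unboundedly many values of order at least $p^{0.48}$. Now apply (i) once and (ii) repeatedly.
\end{proof}

\begin{proposition}\label{unique}
The set $\Sigma$ contains at most one large orbit. In particular, all its elements with $x$ primitive and $c_{12}c_{34}\ne0$ lie in one orbit.
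\end{proposition}

\begin{proof}
The second statement follows from the first and \eqref{yt}. After possibly exchanging the first two entries, we are in one of three cases:
\begin{itemize}
\item[(A)] no entry is parabolic;
\item[(B)] $M_1$ is not parabolic, but $M_2$ or $M_3$ is;
\item[(C)] $M_1$ and $M_2$ are parabolic.
\end{itemize}

\emph{Step 1: reflections.} Suppose that $y$ is primitive and $c_{23}c_{14}\ne0$. Then the $G$-classes of the pairs $(M_2,M_3)$ and $(M_4,M_1)$ determine the tuple up to twists along $M_2M_3$. Hence they determine its orbit.

Replace the partial products $M_1$, $M_1M_2$, $M_1M_2M_3$ by their inverses. This operation is induced by a reflection of the sphere fixing the punctures. It preserves $x$ and $y$, and conjugates the two twists to their inverses. For $e=\pm1$, let $\rho_e$ be this operation followed by conjugation by a matrix whose determinant $d$ has $\chi(-d)=e$. Each entry goes to a conjugate of its inverse. So $\rho_+$ preserves $\Sigma$ and permutes its orbits, and in case (A) so does $\rho_-$.

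Apply Lemma \ref{pairs}(b) to $(M_2,M_2M_3)$ and to $(M_4,M_1)$. It shows that $\rho_e$ preserves the class of $(M_2,M_3)$ exactly when $\chi(c_{23})=e$, and the class of $(M_4,M_1)$ exactly when $\chi(c_{14})=e$.

\emph{Step 2: the values of $y(t)$.} Let $x$ be primitive and $\kappa=uv\ne0$. We show that $y(t)$ takes every value at which the irreducible factors of $\Delta(x,\cdot)$ have certain prescribed quadratic characters.

Write $y=y_0+w+\kappa/w$ with $w=ut^2$. Then $w$ runs through one of the two cosets of the squares of $T(\F_p)$ in a set $\Omega$. Here $\Omega=\F_p^*$ for the split torus and $\Omega=\{w:w^{p+1}=\kappa\}$ for the non-split torus. For $y\in\F_p$ with $\Delta(x,y)\neq0$, the two solutions $w$ lie in $\Omega$ exactly when $\chi(\Delta(x,y))=1$. If $\kappa$ is not a square, they lie in different cosets, so this condition suffices. If $\kappa=l^2$ with $l\in\F_p$, then $\xi=w/l$ lies in $T(\F_p)$ and
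\[y-y_0\pm2l=l(\xi+\xi^{-1}\pm2).\]
The characters of these two factors of $\Delta$ then determine the coset.

\emph{Step 3: comparison of two orbits.} Let $O$ and $O'$ be large orbits. By Lemmas \ref{forced} and \ref{grow}, we can choose points on them with primitive coordinates $x$ and $x'$, and with $uv\neq0$, such that the three polynomials
\[\Delta(x,y),\qquad\Delta(x',y),\qquad(y^2-4)c_{23}c_{14}\]
in $y$ have pairwise no common root, except the forced root if there is one.

Apply Lemma \ref{weil} to the function $y(t)$ of the point on $O$. We obtain primitive values of $y$ on $O$, with $c_{23}c_{14}\neq0$, at which the other irreducible factors of $\Delta(x',y)$ have the characters required in Step 2. The factor belonging to the forced root has the required character automatically, by Lemma \ref{pairs}(c). So these values occur on $O'$ as well.

At the same time we can control $\chi(c_{23})$ and $\chi(c_{14})$. In case (A) both polynomials are squarefree, and both signs can be prescribed. If $c_{23}=y^2-4$, we do this through the sign $e$ of Lemma \ref{weil}. In case (B), $c_{23}$ is a square and $\chi(c_{14})$ can be prescribed. In case (C) both polynomials are squares.

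First take the two signs equal. Step 1 gives $\rho_+O=O$ in all cases, and $\rho_-O=O$ in case (A). Next take a common value of $y$ with $\chi(c_{23})=1$ and, in cases (A) and (B), with $\chi(c_{14})=-1$. In these two cases $\rho_+$ changes only the class of $(M_4,M_1)$. In case (A), $\rho_-$ changes only the class of $(M_2,M_3)$. The class of a pair with a parabolic entry is determined by $y$, by Lemma \ref{pairs}(a). So a product of reflections preserving $O$ takes a point of $O$ into $O'$. Therefore $O=O'$.
\end{proof}

\section{Infinite orbits in characteristic zero}\label{zero}

For a tuple of $n\ge5$ matrices put
\[a_j=\tr M_j,\qquad D_j=M_1\cdots M_j,\qquad x_j=\tr D_j.\]
The traces $x_1=a_1$ and $x_{n-1}=a_n$ are constant on an orbit. We show that on an infinite orbit the others satisfy no relation.

\begin{proposition}\label{dense}
Let $\mathbb K$ be an algebraically closed field of characteristic zero. Suppose that an irreducible non-monomial tuple of non-central matrices in $SL_2(\mathbb K)$ has an infinite orbit. Then the values of $(x_2,\dots,x_{n-2})$ on the orbit are Zariski dense in $\mathbb K^{n-3}$.
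\end{proposition}

\begin{proof}
Take the Zariski closure of the set of all tuples that represent points of the orbit. Choose a component containing infinitely many of these points, and let $M$ be its geometric generic point. Then $M$ is non-monomial and has non-central entries. We work with $M$ and its images under all braids.

Call a block \emph{moving} if the trace of its product $D$ is not in $\mathbb K$. A moving block is irreducible, and so is its complement. Otherwise an eigenvalue of $D$ would be a product of eigenvalues of entries, which lie in $\mathbb K$. A power of the twist along the block preserves the component, and every non-trivial power of $D$ generates a dense subgroup of its torus. Therefore:
\begin{itemize}
\item[$(*)$] Every polynomial identity over $\mathbb K$ satisfied by the tuple remains true when a moving block is conjugated by any element of the torus of its product.
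\end{itemize}

\emph{Step 1: some block of two entries is moving.} Traces of products of at most three entries separate irreducible tuples, so some block is moving. Make its product diagonal. The block has an entry $A$ with $A_{12}\ne0$, and its complement has an entry $B$ with $B_{21}\ne0$. Bring these next to each other by braids inside the block and inside its complement. By \eqref{twist} and $(*)$, the block $(A,B)$ is moving.

\emph{Step 2.} Let $(A,B)$ be moving, with $AB$ diagonal, and let the remaining entries be divided into two non-empty blocks $Y,Y'$. We claim that the products of $Y$ and $Y'$ are not diagonal.

Suppose that one of them is diagonal. Then both are. The blocks can be interchanged at the cost of a diagonal conjugation, so their roles are symmetric. Let $N$ be a non-diagonal entry of $Y$, and move it next to $B$. By \eqref{offdiag}, \eqref{twist} and $(*)$, the block $(B,N)$ is moving. Conjugate it by an element $t$ of the torus of $BN$. We get non-constant families $B^t,N^t$, while all other entries stay fixed. This has two consequences.

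First, the product of $Y$ varies with $t$, so by $(*)$ it is not central.

Second, if the product of $Y'$ is not central, then $A$, $B$ and $N$ are antidiagonal. Indeed, by $(*)$ the matrix $AB^t$ commutes with that product, so $AB^t=\operatorname{diag}(\lambda_t,\lambda_t^{-1})$ with $\lambda_t$ non-constant. As $\tr B^t=A_{22}\lambda_t+A_{11}\lambda_t^{-1}$ is constant, $A$ is antidiagonal. Hence $B^t=B_0+t^2B_++t^{-2}B_-$ is antidiagonal for all $t$. The matrices $B_\pm$ are non-zero and nilpotent, and their kernels are the eigenlines of $BN$. Since they are antidiagonal, these kernels are the coordinate axes. So $BN$ is diagonal and $N$ is antidiagonal.

If some entry outside $(A,B)$ is diagonal, rearrange the blocks so that $Y'$ consists of this entry alone. The second consequence then shows that the tuple is monomial. If no such entry is diagonal, both products are non-central by the first consequence, and the second again shows that the tuple is monomial. This contradiction proves the claim.

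\emph{Step 3.} By Step 2, if $(A,B)$ is moving, the next entry $N$ does not commute with $AB$. So $(B,N)$ is moving. Hence all cyclically adjacent pairs of that tuple are moving. The move \eqref{braid} preserves the product of one adjacent pair, so the same is true of every braid image, including $M$ itself.

Fix $2\le j\le n-2$, and conjugate $(M_j,M_{j+1})$ by the torus of its product. This fixes $x_i$ for $i\ne j$. By Step 2, $D_{j-1}$ does not commute with $M_jM_{j+1}$, so $x_j$ varies. By $(*)$, if a polynomial over $\mathbb K$ vanishes at $(x_2,\dots,x_{n-2})$, so does each of its coefficients with respect to $x_j$. Doing this for every $j$ shows that the polynomial is zero.
\end{proof}

\Def The \emph{faces} of a tuple are the pairs $F_j=(D_{j-1},M_j)$ for $2\le j\le n-2$, and $F_{n-1}=(M_{n-1},M_n)$. $\square$

\medskip
The face $F_j$ is irreducible exactly when $c(x_{j-1},a_j;x_j)\ne0$.

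\begin{lemma}\label{escape}
Fix $n\ge5$ and $d$. There is $L$ such that, for large $p$, every orbit in $\Ni(\mathbf C)$ with more than $L$ points contains a tuple with the following properties. All of $x_2,\dots,x_{n-2}$ have order greater than $d$, all faces are irreducible, and $x_3$ is generic with respect to $a_1,a_2,a_3$.
\end{lemma}

\begin{proof}
The properties amount to $\Phi(a_1,\dots,a_n,x_2,\dots,x_{n-2})\ne0$ for a fixed integer polynomial $\Phi$, which is non-zero for every value of the $a_i$. If the lemma fails, there is a sequence of orbits on which $\Phi$ vanishes, with primes and sizes tending to infinity.

Choose a tuple in each orbit, and pass to an ultraproduct of the fields $\overline\F_p$. We obtain an irreducible non-monomial tuple of non-central matrices in characteristic zero, and $\Phi$ vanishes on its orbit. This orbit is infinite. Otherwise a subgroup of finite index, being finitely generated, would fix almost all of the chosen tuples up to $GL_2(\F_p)$, and their orbits would have bounded size. This contradicts Proposition \ref{dense}.
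\end{proof}

\section{Construction of the main orbit}\label{mainorbit}

\Def For $2\le j\le n-2$, the \emph{window} $W_j$ is the reduction $(D_{j-1},M_j,M_{j+1},D_{j+1}^{-1})$. A tuple in $C_1\times\dots\times C_n$ is \emph{standard} if $x_2,\dots,x_{n-2}$ are primitive, all faces are irreducible, and all windows are generic. $\square$

\medskip
Braiding inside $W_j$ changes no $x_i$ except $x_j$, and the class of no face except $F_j$ and $F_{j+1}$. A standard tuple generates $G$, because $D_2$ and $D_3$ do.

\Def Given the other traces, a primitive value of $x_j$ is \emph{admissible} if it makes $F_j$ and $F_{j+1}$ irreducible, and is generic with respect to the other three traces in each of the windows $W_{j\pm1}$ that exists. $\square$

\medskip
Admissibility excludes a bounded set of primitive values, with a bound independent of $n$.

\begin{lemma}\label{standard}
Let $p$ exceed an absolute constant, and let $n\ge5$. For every $\mathbf C$, standard tuples exist and lie in a single orbit. Call it the \emph{main orbit}. Every braid takes main orbits to main orbits.
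\end{lemma}

\begin{proof}
Choose admissible values of $x_2,\dots,x_{n-2}$ one after another, each time imposing the conditions that involve only traces already chosen. If $C_1,C_2$ are both parabolic, also impose on $x_2$ the condition of Lemma \ref{pairs}(c), and do the same at the other end. By Lemma \ref{pairs}, faces with these traces and with entries in the given classes exist. Elements of $G$ with the same trace other than $\pm2$ are conjugate, so the faces glue to a tuple. Since $n\geq 5$, every window contains one of the chosen traces. So the tuple is standard.

Let $M$ and $M'$ be standard. Construct a third standard tuple $M''$ as above. This time require each $x_j''$ to be admissible for every choice of the neighbouring traces among those of $M$, of $M'$, and those of $M''$ already chosen. This still excludes a bounded set at each step.

We transform $M$ into $M''$ by treating $j=2,\dots,n-2$ in turn. Before step $j$ the traces are $x_2'',\dots,x''_{j-1},x_j,\dots,x_{n-2}$. The window $W_j$ is generic, $x_j$ is primitive, and the two faces of the window are irreducible. By Proposition \ref{unique} we can braid inside $W_j$ so that $F_j$ becomes conjugate to $F_j''$. At the last step we prescribe $F_{n-1}$ as well. Now all faces are conjugate to those of $M''$. Since the $x_j''$ are primitive, the two tuples differ by a common conjugation and twists along the $D_j$. The same applies to $M'$.

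Finally, apply \eqref{braid} at positions $j,j+1$ of a standard tuple. If $j=1$ or $j=n-1$, the result is standard. Otherwise the new window $W_j$ is generic and has a large orbit. By Lemma \ref{grow} we can make $x_j$ admissible, and the tuple is then standard.
\end{proof}

By \eqref{yt}, the main orbit has at least $(p-1)/4$ points.

\section{Proof of the classification}\label{proof}

\begin{lemma}\label{five}
There is an absolute constant $L_1$ such that, for $n=5$ and large $p$, every orbit in $\Ni(\mathbf C)$ with more than $L_1$ points is the main orbit.
\end{lemma}

\begin{proof}
Among five classes, either three are parabolic or three are not. By Lemma \ref{standard} we may reorder the classes so that these three come first. Apply Lemma \ref{escape} with $d=4L_0+4$. The window $W_2=(M_1,M_2,M_3,D_3^{-1})$ is generic, and twisting along $D_2$ gives more than $L_0$ values of $\tr M_2M_3$. By Proposition \ref{gap}, the orbit of $W_2$ has at least $p$ points on the cubic surface. Two coordinates determine at most two points of the surface, so this orbit is large.

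It remains to make $W_3$ generic and large too. By Lemma \ref{grow} we may assume that $Q=M_2M_3$ has primitive trace and that $(M_2,M_3)$ and $(M_1,Q)$ are irreducible. Let $T$ be the torus of $Q$. The matrix $D_3=M_1Q$ is not in $T$ and has non-zero trace, so it does not normalize $T$. After a twist along $M_4M_5=D_3^{-1}$, if necessary, we therefore have $M_4\notin T$.

Conjugate $(M_2,M_3)$ by $t\in T(\F_p)$. By \eqref{twist}, both $x_2$ and $\tr M_3M_4$ take each value at most four times. So we can choose $t$ with these properties:
\begin{itemize}
\item $x_2$ and $\tr M_3M_4$ have order at least $p^{0.6}$;
\item $(M_1,M_2)$ and $(M_3,M_4)$ are irreducible;
\item $x_2$ is generic with respect to $a_3,a_4,a_5$;
\item $D_2$ does not commute with $M_5$.
\end{itemize}
The last condition excludes at most two further values of $x_2$. Indeed, if it fails, then $D_2$ lies in a torus containing $M_5$. On this torus the equation $\tr(D_2^{-1}D_3)=a_3$ has at most two solutions, because $D_3$ is fixed and $\tr D_3\ne0$.

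Now $W_3=(D_2,M_3,M_4,M_5)$ is generic, and $D_2$ does not commute with $M_3M_4$. Twisting along $M_3M_4$ gives at least $p^{0.6}/4$ values of $x_3$, so the orbit of $W_3$ is large. By Lemma \ref{grow} we make $x_3$ admissible without changing $x_2$. Then $W_2$ is generic, and twisting along $D_2$ shows that its orbit is large. We make $x_2$ admissible, and the tuple is standard.
\end{proof}

\begin{lemma}\label{seven}
There is an absolute constant $L_2$ such that, for $5\le n\le7$ and large $p$, every orbit in $\Ni(\mathbf C)$ with more than $L_2$ points is the main orbit.
\end{lemma}

\begin{proof}
Apply Lemma \ref{escape} with $d=4L_1+10$. For $j=2,\dots,n-3$ in turn, consider the reduction
\[V_j=(D_{j-1},M_j,M_{j+1},M_{j+2},D_{j+2}^{-1}).\]
Its entries are non-central. It generates $G$, because $D_j$ and $D_{j+1}$ do. Twisting along $D_j$ gives more than $L_1$ points of its orbit. By Lemma \ref{five} it can be braided to any standard tuple with the same classes. So we can replace $x_j$ and $x_{j+1}$ by successively chosen values that are admissible for the whole tuple. All the $x_i$ still have order greater than $d$, and all faces stay irreducible. After the last step the tuple is standard.
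\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider first an exceptional tuple and a lift of it with finite orbit. The entries of the lift are non-central. The group it generates maps onto $G$, so it has no solvable subgroup of index at most $60$. It is therefore Zariski dense. By Theorem A we have $n\le6$, and the orbit in $\Ni(\mathbf C)$ has at most $2\cdot192$ points. In particular the main orbit contains no exceptional tuple.

Let $n\le7$. Let $\Gamma$ be the intersection of all subgroups of index at most $L_2$ in the pure braid group; it has finite index. Let $\mathcal Y$ be the scheme over $\Z$ of tuples for which the traces of all words are invariant under $\Gamma$. It is affine of finite type. So for large $p$ every point of $\mathcal Y(\F_p)$ lies on a component whose coordinate ring $S$ is a finitely generated domain of characteristic zero. Embed $S$ in $\C$. If the point generates $G$, the tautological tuple over $S$ is irreducible, and so its orbit is finite. Thus every orbit in $\Ni(\mathbf C)$ with at most $L_2$ points is exceptional. With Lemma \ref{seven}, this proves the theorem for $n=5,6,7$.

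For $n\ge8$ we use induction, with no further dependence of $p_0$ on $n$. Let $M\in\Ni(\mathbf C)$. We first braid it so that $(M_1M_2,M_3,\dots,M_n)$ generates $G$ and has non-central entries. By a theorem of Whiston and Saxl \cite{WS}, every generating set of $PSL_2(\F_p)$, and hence of $G$, contains a generating subset of at most four elements. Move four such entries unchanged to the end. If $M_1M_2$ is non-central, we are done. Otherwise $M_2=\pm M_1^{-1}$. Bring an entry $N$ that does not commute with $M_2$ to the third position, and merge $M_2$ with $N$. The product is non-central, and the reduction still generates $G$ because it contains $M_1$. A rotation brings the merged block to the front.

By induction we may assume that $(M_1M_2,M_3,\dots,M_n)$ is standard. Then $V_2=(M_1,M_2,M_3,M_4,D_4^{-1})$ generates $G$, because $D_3$ and $D_4$ do. Twisting along $D_3$ gives at least $(p-1)/4>L_1$ points of its orbit. By Lemma \ref{five} we can make $x_2$ and $x_3$ admissible. The tuple is now standard, and by Lemma \ref{standard} the original tuple lies in the main orbit.
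\end{proof}

\begin{proof}[Proof of Corollary \ref{hurwitz}]
The components are the orbits of generating tuples in the given classes. Lift the classes to classes $C_i$ of $G$. A class consists of involutions exactly when $C_i=-C_i$. If this happens for some $i$, every tuple lifts to $\Ni(\mathbf C)$, and there is one orbit. Otherwise the set of tuples is identified with the disjoint union of $\Ni(C_1,C_2,\dots,C_n)$ and $\Ni(-C_1,C_2,\dots,C_n)$. Each of these is one orbit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{approx}]
For large $p$ the reduction of $M$ has non-central entries, generates $G$ by Dickson's list, and has more than $2\cdot192$ points in its orbit. So it is not exceptional, and Theorem \ref{main} applies.
\end{proof}

\section{Discussion}\label{discussion}

For a fixed finite group, the theorem of Conway and Parker \cite[Appendix]{FV} describes the braid orbits when each class occurs many times, where ``many'' depends on the group. Corollary \ref{hurwitz} shows that for $PSL_2(\F_p)$ with $p$ large, seven branch points suffice, whatever their classes.

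For a fixed small topological type and growing $p$, earlier work concerns cubic surfaces. Bourgain, Gamburd and Sarnak \cite{BGS} found a giant orbit on the Markoff surface, and Chen \cite{Chen1} completed the proof of transitivity for large $p$. Kingsbury-Neuschotz \cite{KN} treated the surfaces \eqref{cubic} under the group of Vieta involutions. He found the giant orbits for all large primes, and a complete classification for a set of primes of density one. Chen \cite{Chen2} then settled the once-punctured torus for all large primes. Theorem \ref{main} concerns varieties of every even dimension $2n-6\ge4$, and it holds for all large primes.

Section \ref{large} builds on the character sums of \cite{BGS}. The splitting of a conic into two twist orbits, and the lifting of orbits of bounded size to characteristic zero, both appear in \cite{KN}. We could not quote the transitivity results of \cite{KN}. Vieta involutions reverse orientation, so they do not extend from a window to a longer tuple. Gluing also requires tuples up to conjugation by $G$, which is finer than equality of traces.

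From \cite{Chen2} we take three ideas: a Hurwitz curve of degree less than $p$ has good reduction, purity carries good reduction of covers to the cusps, and the place above $p$ can be varied. Chen obtains good reduction of the generic cover from an analysis of stable models. We obtain it from one cusp with good reduction, which equidistribution and the Okamoto transformation provide. The role of that transformation is analogous to that of middle convolution in \cite{LLL}, where it produces unitary local systems. Twist flows were used to study Zariski closures of orbits by Golsefidy and Tamam \cite{GT}, and Section \ref{zero} is in the same spirit.

Theorem A, whose proof relies in part on computer calculations, is used only to bound and list the exceptional orbits and to exclude them for $n\ge7$. We have not computed $p_0$. We make no claim about small primes or about the fields $\F_{p^m}$ with $m>1$. For large $m$ the lower bound $p$ of Proposition \ref{gap} would be too weak for the estimates of Section \ref{large}.

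\section*{Conclusions}

For all primes above an absolute constant, the braid orbits of five or more non-central monodromy matrices generating $SL_2(\F_p)$ are determined. Each choice of conjugacy classes has one main orbit. Every other orbit is the reduction of a finite orbit of characteristic zero, and such orbits occur only for five or six matrices.

\begin{thebibliography}{99}

\bibitem{AP} N. Alon, Y. Peres, Uniform dilations, Geom. Funct. Anal. 2 (1992), 1--28.

\bibitem{BGS} J. Bourgain, A. Gamburd, P. Sarnak, Markoff triples and strong approximation, C. R. Math. 354 (2016), 131--135; Markoff surfaces and strong approximation: 1, arXiv:1607.01530.

\bibitem{BW} I. Bouw, S. Wewers, Stable reduction of modular curves, in: Modular Curves and Abelian Varieties, Progr. Math. 224, Birkh\"auser, 2004.

\bibitem{BM} S. Bronstein, A. Maret, Tykhyy's conjecture on finite mapping class group orbits, arXiv:2409.04379.

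\bibitem{CL} S. Cantat, F. Loray, Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation, Ann. Inst. Fourier 59 (2009), 2927--2978.

\bibitem{Chen1} W. Y. Chen, Nonabelian level structures, Nielsen equivalence, and Markoff triples, Ann. of Math. 199 (2024), 301--443.

\bibitem{Chen2} W. Y. Chen, Stable reduction and large Nielsen orbits on generalized Markoff surfaces, arXiv:2610.16407.

\bibitem{CZ} P. Corvaja, U. Zannier, Greatest common divisors of $u-1$, $v-1$ in positive characteristic and rational points on curves over finite fields, J. Eur. Math. Soc. 15 (2013), 1927--1942.

\bibitem{Del} P. Deligne, Applications de la formule des traces aux sommes trigonom\'etriques, in: SGA $4\frac12$, Lecture Notes in Math. 569, Springer, 1977.

\bibitem{FV} M. Fried, H. V\"olklein, The inverse Galois problem and rational points on moduli spaces, Math. Ann. 290 (1991), 771--800.

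\bibitem{GT} A. S. Golsefidy, N. Tamam, Closure of orbits of the pure mapping class groups in the character variety, Proc. Natl. Acad. Sci. USA (2025).

\bibitem{SGA} A. Grothendieck, Rev\^etements \'etales et groupe fondamental (SGA 1), Lecture Notes in Math. 224, Springer, 1971.

\bibitem{KN} N. Kingsbury-Neuschotz, Strong approximation for the relative character variety of the four-times punctured sphere, arXiv:2603.04096.

\bibitem{LLL} Y. H. J. Lam, A. Landesman, D. Litt, Finite braid group orbits on $SL_2$-character varieties, arXiv:2308.01376.

\bibitem{LS} H. Lange, U. Stuhler, Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe, Math. Z. 156 (1977), 73--83.

\bibitem{LT} O. Lisovyy, Yu. Tykhyy, Algebraic solutions of the sixth Painlev\'e equation, J. Geom. Phys. 85 (2014), 124--163.

\bibitem{Mac} A. M. Macbeath, Generators of the linear fractional groups, Proc. Sympos. Pure Math. 12 (1969), 14--32.

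\bibitem{Mon} P. Monsky, Mason's theorem and syzygy gaps, J. Algebra 303 (2006), 373--381.

\bibitem{RW} M. Romagny, S. Wewers, Hurwitz spaces, S\'emin. Congr. 13, Soc. Math. France, 2006, 313--341.

\bibitem{T} Yu. Tykhyy, Finite orbits of monodromies of rank two Fuchsian systems, arXiv:2010.08477.

\bibitem{W} S. Wewers, Deformation of tame admissible covers of curves, in: Aspects of Galois Theory, London Math. Soc. Lecture Note Ser. 256, 1999, 239--282.

\bibitem{WS} J. Whiston, J. Saxl, On the maximal size of independent generating sets of $PSL_2(q)$, J. Algebra 258 (2002), 651--657.

\end{thebibliography}

\end{document}
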